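\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Weyl}{\mathbb{A}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\md}{\operatorname{-mod}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
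\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Conj}[Thm]{Conjecture}
\numberwithin{equation}{section}
\title{Abelian localization for symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine exactly when abelian localization holds for the symplectic reflection algebra of an arbitrary finite subgroup of a symplectic group.
\end{abstract}
\maketitle

\section{Introduction}
Let $\mathfrak g$ be a complex semisimple Lie algebra. The theorem of Beilinson and Bernstein, \cite{BB}, says when global sections identify twisted $D$-modules on the flag variety with modules over a central quotient of $U(\mathfrak g)$. The condition has a characteristic shape: each coroot taking an integer value on the twist imposes one inequality, and the other coroots impose nothing.

There is a parallel question for the symplectic reflection algebras $H_c$ of Etingof and Ginzburg, \cite{EG}, attached to a finite group $W\subset\operatorname{Sp}(V)$. The cotangent bundle of the flag variety is replaced by a $\Q$-factorial terminalization $X$ of $V/W$, which for most $W$ is singular. Losev, \cite{L_der}, extending \cite{BK,GL}, constructed a sheaf of algebras $\Hcal_c$ on $X$ with global sections $H_c$, and showed that $R\Gamma$ is a derived equivalence for every $c$. One says that {\it abelian localization holds} if $\Gamma$ itself is an equivalence between coherent $\Hcal_c$-modules and finitely generated $H_c$-modules.

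Most earlier results concern smooth $X$. Symmetric groups were treated in \cite{GS,KR} and Kleinian groups in \cite{Bo}. General sufficient conditions for exactness of global sections appear in \cite{BPW,MN}. For $W=G(\ell,1,n)$, Losev proved in \cite{L_cyc} that abelian localization holds if the parameter $\kappa$ is nonzero and two orders on multipartitions have a common refinement. His later paper \cite{L_loc} settles the question for the spherical subalgebras of these Cherednik algebras. For $H_c$ itself and any smooth $X$, \cite[Theorem 1.5.1]{L_loc} gives a sufficient condition, which applies outside finitely many ``singular'' hyperplanes; the true locus is expected there to be larger. For singular $X$, localization for sufficiently ample parameters is proved in \cite[Section 3]{L_der}.

Here we give a necessary and sufficient condition, valid for every $W$ and every $c$. The parameters where $H_c$ is not simple form a union of hyperplanes $\{\alpha=1\}$, with $\alpha$ linear. We prove that abelian localization holds if and only if every such $\alpha$ with $\alpha(c)=1$ is positive on the ample cone of $X$. In particular, it holds whenever the real part of $c$ is nef. For $G(\ell,1,n)$ the condition is an explicit list of inequalities, and $\kappa=0$ is allowed.

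For general $W$ there is no category $\Str$, so the method of \cite{L_cyc} is not available. We use three other ingredients. First, in characteristic $p$ a complex of $k[[V]]\#W$-modules without higher self-extensions deforms to the Weyl algebra, and splitting the Weyl algebra turns it into another complex of $k[[V]]\#W$-modules. This comes from the construction of tilting bundles in \cite{BK,Ka}. We iterate the operation and show that it divides twists by line bundles by $p$, so that twists with $p$-power denominators make sense. Second, a count of direct summands, in the spirit of Hilbert--Kunz theory \cite{Mo,SV}, shows that the resulting family stays constant as long as certain polynomials stay positive. This picture is suggested by the real variations of stability of \cite{ABM}. Third, the walls of the family are preserved by multiplication by $p$, and this forces them to be rational hyperplanes.

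Section \ref{S:prelim} collects the results we quote and states the main result, Theorem \ref{Thm:main}, with two corollaries. The proofs are in Section \ref{S:proof}. Section \ref{S:open} proposes an extension to other symplectic singularities.

\section{Preliminaries}\label{S:prelim}
\subsection{Terminalizations}\label{SS:term}
Let $(V,\omega)$ be a complex symplectic vector space of dimension $2n$, identified with its dual, and let $W\subset\operatorname{Sp}(V)$ be finite. We assume $V^W=0$, since invariant vectors only contribute a Weyl algebra as a tensor factor. An element $\sigma\in W$ is a {\it symplectic reflection} if $V^\sigma$ has codimension $2$. Put $Y=V/W$ and $R=\C[V]\#W$.

Fix a $\Q$-factorial terminalization $X\to Y$; see \cite[Section 2.2]{L_der}. This morphism is projective, $\C^\times$-equivariant and semismall, and is an isomorphism over $Y^{reg}$. Thus each exceptional prime divisor maps onto the image of $V^\sigma$ for a symplectic reflection $\sigma$. The variety $X$ is normal, $X^{reg}$ is symplectic, and $\operatorname{codim}X^{sing}\geqslant4$. The first Chern class identifies $\Pic(X)\otimes\C$ with $H^2(X^{reg},\C)$.

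A {\it Procesi sheaf} is a $\C^\times$-equivariant coherent sheaf $\Pro$ on $X$ with a graded $\C[Y]$-algebra isomorphism $\End(\Pro)\cong R$, such that $\Pro^W=\Str_X$ and $\Rcal:=\mathcal{E}nd(\Pro)$ is maximal Cohen--Macaulay with no higher cohomology. It is locally free on $X^{reg}$.

\subsection{Algebras and sheaves}
Let $\cc$ be the space of conjugation invariant functions on the set of symplectic reflections. If $\cc=0$, then $X=Y$ and there is nothing to prove, so we assume $\cc\ne0$. For $c\in\cc$, the algebra $H_c$ is the quotient of $T(V)\#W$ by the relations
$$[u,v]=\omega(u,v)+\sum_\sigma c(\sigma)\,\omega_\sigma(u,v)\,\sigma,$$
where $\omega_\sigma$ has kernel $V^\sigma$ and agrees with $\omega$ on $(\sigma-1)V$. We have $\gr H_c=R$. Also $H_0=\Weyl\#W$, where $\Weyl=\Weyl(V)$ is the Weyl algebra. Let $e\in\C W$ be the averaging idempotent. The parameter $c$ is {\it spherical} if $H_ceH_c=H_c$.

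Filtered quantizations of $\Str_X$, which are sheaves in the conical topology, are indexed by $H^2(X^{reg},\C)$. By \cite{L_der}, there are a Procesi sheaf $\Pro$ and an affine isomorphism $\cc\cong H^2(X^{reg},\C)$ with the following property. If $\Dcal_c$ is the quantization indexed by $c$, then $\Pro$ deforms to a right $\Dcal_c$-module $\Pro_c$, and its endomorphism sheaf $\Hcal_c$ satisfies
$$\gr\Hcal_c=\Rcal,\qquad \Gamma(\Hcal_c)=H_c,\qquad e\Hcal_ce=\Dcal_c.$$
All these objects come in families over $\cc$. We fix such data.

The linear part of the affine isomorphism identifies $\Pic(X)\otimes\Q$ with a rational form $\cc_\Q$ of $\cc$. So the ample cone becomes an open cone in $\cc_\R$, which depends on $\Pro$ as well as on $X$. The origin of $\cc$ is always the parameter $c=0$ of $\Weyl\#W$.

\subsection{Derived equivalence}\label{SS:der}
An $\Hcal_c$-module is {\it coherent} if it has a complete and separated filtration whose associated graded sheaf is coherent. We use the following results of Losev. Parts (1)--(3) are proved in \cite[Sections 3--5]{L_der}, see in particular Theorems 1.1 and 1.3 there. Part (4) is \cite[Theorem 4.2.1]{L_comp}.

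\begin{Thm}\label{Thm:known}
\begin{enumerate}
\item The functor $R\Gamma$ gives equivalences $D^b(\Coh\Rcal)\cong D^b(R\md)$ and $D^b(\Coh\Hcal_c)\cong D^b(H_c\md)$. Their inverses are $\Rcal\otimes^L_R\bullet$ and $\Hcal_c\otimes^L_{H_c}\bullet$.
\item The idempotent $e$ gives a Morita equivalence between $\Hcal_c$ and $\Dcal_c$, and these sheaves of algebras are simple.
\item The category $\Coh\Dcal_c$ depends only on $c$ modulo the image of $\Pic(X^{reg})$.
\item The algebra $H_c$ is simple for $c$ outside a countable union of proper subvarieties.
\end{enumerate}
\end{Thm}

For $\chi\in\Pic(X)$, the line bundle $\Str(\chi)$ quantizes to an invertible $\Dcal_{c+\chi}$-$\Dcal_c$-bimodule $\Dcal_{c,\chi}$. The corresponding $\Hcal_{c+\chi}$-$\Hcal_c$-bimodule is
$$\Hcal_{c,\chi}=\mathcal{H}om_{\Dcal_c^{opp}}(\Pro_c,\Pro_{c+\chi}\otimes\Dcal_{c,\chi}).$$
We have $\gr\Hcal_{c,\chi}=\Rcal(\chi)$. This is clear on $X^{reg}$, and it extends to $X$ because $\Rcal$ has depth at least $4$ along $X^{sing}$. Again the construction works in a family over $\cc$.

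\subsection{Rigid complexes}
For perfect complexes $M,N$ over a ring, write $M\geqslant N$ if $\Hom(M,N[i])=0$ for all $i>0$. We call $M$ {\it rigid} if $M\geqslant M$. A rigid complex is {\it silting} if it generates the perfect complexes as a thick subcategory. We write $\add M$ for the category of summands of finite direct sums of copies of $M$.

Let $\Pi$ be an algebra that is finite and free over a central subalgebra $K[[x_1,\dots,x_d]]$, where $K$ is a field. Its perfect complexes form a Krull--Schmidt category. By \cite[Theorems 2.11 and 2.27]{AI}, the relation $\geqslant$ is a partial order on the categories $\add M$ with $M$ silting, and the distinct indecomposable summands of a silting complex form a basis of $K_0$.

The next lemma is standard; compare \cite{Ri} for (2) and \cite{DK} for (3). A bar denotes derived reduction modulo some of the $x_i$.

\begin{Lem}\label{Lem:lift}
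\begin{enumerate}
\item We have $M\geqslant N$ if and only if $\bar M\geqslant\bar N$. In this case every morphism $\bar M\to\bar N$ lifts. A lift of an isomorphism is an isomorphism.
\item A rigid complex over $\bar\Pi$ lifts to $\Pi$, uniquely up to isomorphism. The lift of a silting complex is silting.
\item Two rigid $\Pi$-modules of projective dimension at most $1$ with the same class in $K_0(\Pi\operatorname{-proj})$ are isomorphic.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The complex $\Hom^\bullet(M,N)$ is a bounded complex of finite free $K[[x]]$-modules, so its top cohomology commutes with reduction. Now use Nakayama's lemma. For the last claim, apply it to the cone.

(2) The differential lifts order by order, because the obstructions lie in $\Hom(\bar M,\bar M[2])=0$. Uniqueness follows from (1). Suppose $\bar M$ is silting, and let $N$ be perfect. After a shift, $\bar M\geqslant\bar N$. By \cite[Proposition 2.24]{AI} there are triangles $\bar N_{i+1}\to\bar M_i\to\bar N_i$ with $\bar N_0=\bar N$, $\bar M_i\in\add\bar M$, $\bar M\geqslant\bar N_i$, and $\bar N_i=0$ for large $i$. By (1) they lift one after another. So $M$ generates $N$.

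(3) After adding contractible summands, the two resolutions have the same terms. Write them as $\partial,\partial':P_1\to P_0$, and reduce modulo all $x_i$. Rigidity says that $\bar\partial$ and $\bar\partial'$ have open orbits under $\operatorname{Aut}\bar P_1\times\operatorname{Aut}\bar P_0$ in $\Hom(\bar P_1,\bar P_0)$. So the reduced complexes are isomorphic over the algebraic closure of $K$, and hence over $K$ by the Noether--Deuring theorem. Now apply (1).
\end{proof}

\subsection{Main result and corollaries}
\begin{Thm}\label{Thm:main}
Let $W\subset\operatorname{Sp}(V)$ be any finite group as above.
\begin{enumerate}
\item There is a set $\Xi$ of nonzero linear functions on $\cc_\Q$ such that $H_c$ fails to be simple exactly when $\alpha(c)=1$ for some $\alpha\in\Xi$. The hyperplanes $\{\alpha=1\}$ form finitely many orbits under translations by a lattice in $\cc_\Q$. Each $\alpha\in\Xi$ is either positive or negative on the whole ample cone of $X$.
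\item For any $c\in\cc$, the functor $\Gamma:\Coh\Hcal_c\to H_c\md$ is an equivalence if and only if every $\alpha\in\Xi$ with $\alpha(c)=1$ is positive on the ample cone.
\end{enumerate}
\end{Thm}

We call $c$ {\it dominant} if it satisfies the condition in (2).

\begin{Cor}\label{Cor:gen}
\begin{enumerate}
\item If $\operatorname{Re}c$ lies in the closure of the ample cone, then abelian localization holds.
\item If $c,c'$ are dominant and $c-c'$ lies in the image of $\Pic(X^{reg})$, then $H_c$ and $H_{c'}$ are Morita equivalent.
\item The functor $\Gamma:\Coh\Dcal_c\to eH_ce\md$ is a quotient functor for dominant $c$. It is an equivalence if and only if $c$ is dominant and spherical.
\end{enumerate}
\end{Cor}

For $W=G(\ell,1,n)$ with $\ell,n\geqslant2$, take linear coordinates $\kappa,h_0,\dots,h_{\ell-1}$ on $\cc$, with the $h_j$ defined up to a common summand, in which the Hecke algebra has parameters $q=e^{2\pi\sqrt{-1}\kappa}$ and $Q_j=e^{2\pi\sqrt{-1}(h_j+j/\ell)}$.

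\begin{Cor}\label{Cor:cyc}
Let $W=G(\ell,1,n)$, and let $\theta\in\cc_\R$ be ample. Abelian localization holds at $c$ if and only if both of the following hold.
\begin{itemize}
\item If $\kappa(c)$ is rational with denominator in $\{2,\dots,n\}$, then $\kappa(c)\kappa(\theta)>0$.
\item If $\alpha=h_i-h_j+m\kappa$, where $i\ne j$ and $m$ is an integer with $|m|<n$, and if $\alpha(c)\in\frac{j-i}{\ell}+\Z$, then $\alpha(c)\alpha(\theta)>0$.
\end{itemize}
\end{Cor}

\begin{Rem}
For general $W$, Theorem \ref{Thm:main} characterizes $\Xi$ in terms of the algebras $H_c$ but does not list its elements. We also do not determine which parameters are spherical.
\end{Rem}

\section{Proof of the main theorem}\label{S:proof}
\subsection{Translation bimodules}\label{SS:transl}
Choose ample classes $\chi_1,\dots,\chi_r\in\Pic(X)$ forming a basis of $\cc_\Q$. Let $\Lambda$, $\Lambda^+$ and $\mathsf C$ be the lattice, the monoid and the open cone that they generate. After replacing the $\chi_j$ by multiples, we may assume:
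\begin{itemize}
\item $\Str(\chi_j)$ is globally generated and equals $\Str(-D_j)$ for an exceptional divisor $D_j$;
\item $H^i(X,\Rcal(\chi))=0$ for all $i>0$ and $\chi\in\Lambda^+$.
\end{itemize}
The first uses that the class group of $Y$ is finite. The second is Serre vanishing for the ample bundle $\bigoplus_j\Str(\chi_j)$. Global sections of $\Str(-D_j)$ are regular on $Y^{reg}$, hence everywhere, so $D_j$ is effective.

Thus $I_\chi:=\Gamma(\Rcal(\chi))$ is a two-sided ideal of $R$ for $\chi\in\Lambda^+$. By Theorem \ref{Thm:known}(1),
\begin{equation}\label{eq:I}
\Rcal\otimes^L_RI_\chi=\Rcal(\chi),\qquad I_\chi\otimes^L_RI_\psi=I_{\chi+\psi}.
\end{equation}
The functor $M\mapsto M(\chi):=I_\chi\otimes^L_RM$ is the autoequivalence corresponding to tensoring with $\Str(\chi)$. Taking inverses, we define $M(\chi)$ for all $\chi\in\Lambda$.

Identify $K_0(R)$ with the representation ring $K_0(W)$ by sending $\C[V]\otimes U$ to $U$. A general section of $\Str(\chi_j)$ embeds a given coherent $\Rcal$-module $\mathcal F$ into $\mathcal F(\chi_j)$, and the cokernel has support of smaller dimension. Hence $\Lambda$ acts on $K_0(W)$ by commuting unipotent operators. So
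$$\beta(\chi):=[R(\chi)]\in K_0(W)$$
is a polynomial in $\chi$ with rational coefficients.

For $\chi\in\Lambda^+$ put $B_{c,\chi}=\Gamma(\Hcal_{c,\chi})$. These bimodules form a flat family over $\cc$, and $\gr B_{c,\chi}=I_\chi$. We have
\begin{equation}\label{eq:B}
R\Gamma(\Hcal_{c,\chi}\otimes\M)=B_{c,\chi}\otimes^L_{H_c}R\Gamma(\M).
\end{equation}
So $B_{c,\chi}\otimes^L\bullet$ is a derived equivalence, and $B_{c+\chi,\psi}\otimes^LB_{c,\chi}=B_{c,\chi+\psi}$. We call $B_{c,\chi}$ {\it projective} if it is projective as a left module. This holds exactly when the derived equivalence is $t$-exact, and then $B_{c,\chi}$ is a projective generator.

Part (1) of the next lemma is the criterion of \cite[Section 5.3]{BPW}, also used in \cite{L_cyc}.

\begin{Lem}\label{Lem:crit}
Let $0\ne\theta\in\Lambda^+$.
\begin{enumerate}
\item Abelian localization holds at $c$ if and only if $B_{c+m\theta,\theta}$ is projective for all integers $m\geqslant0$.
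\item $H_c$ is simple if and only if $B_{c+m\theta,\theta}$ is projective for all $m\in\Z$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Suppose the bimodules are projective, and let $\M$ be coherent. By Serre vanishing for $\gr\M$, the left side of (\ref{eq:B}) lies in degree $0$ for $\chi=m\theta$ with $m\gg0$. Hence so does $R\Gamma(\M)$, and the derived equivalence $R\Gamma$ is $t$-exact.

Conversely, suppose $\Gamma$ is an equivalence. Then every coherent module is a quotient of a free one, so higher cohomology vanishes by descending induction. For coherent $\M$, the left side of (\ref{eq:B}) lies in degrees $\geqslant0$ and the right side in degrees $\leqslant0$. So each $B_{c,m\theta}\otimes^L\bullet$ is $t$-exact, and hence so is each $B_{c+m\theta,\theta}\otimes^L\bullet$.

(2) The condition says that $B_{c,\chi}$ and $B_{c-\chi,\chi}$ are projective for all $\chi=m\theta$, $m\geqslant0$. For any $c'$ and $i>0$, consider the bimodule
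$$\Ext^i_{H_{c'+\chi}}(B_{c',\chi},H_{c'+\chi})=H^i(X,\Hcal_{c'+\chi,-\chi}).$$
It has a good filtration whose associated graded is a subquotient of $H^i(X,\Rcal(-\chi))$, a finitely generated torsion $\C[Y]$-module. So it is finitely generated on each side and has Gelfand--Kirillov dimension less than $2n$. Both of its annihilators are therefore nonzero. If $H_c$ is simple, this bimodule must vanish for $c'=c$ and $c'=c-\chi$, which gives projectivity.

For the converse we use the splitting argument of \cite{BB} on $X\times X$. Since $B_{c,\chi}$ is projective, its localization $\Hcal_{c,\chi}$ is a summand of a free module. So $\sum a_ib_i=1$ in $H_c$ for some $b_i\in\Gamma(\Hcal_{c,\chi})$ and $a_i\in\Gamma(\Hcal_{c+\chi,-\chi})$. Since $B_{c-\chi,\chi}$ is a generator, we similarly get $\sum b'_ja'_j=1$ with $b'_j\in\Gamma(\Hcal_{c-\chi,\chi})$ and $a_j'\in\Gamma(\Hcal_{c,-\chi})$.

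Let $\M$ be a coherent module over the quantization $\Hcal_c\widehat\boxtimes\Hcal_c^{opp}$ of $\Rcal\boxtimes\Rcal^{opp}$. The formula $x=\sum a_i(b_i\otimes x\otimes b_j')a_j'$ makes $\M$, as a sheaf of vector spaces, a summand of a finite sum of copies of $\Hcal_{c,\chi}\otimes\M\otimes\Hcal_{c-\chi,\chi}$. For $m\gg0$ the latter has no higher cohomology, by Serre vanishing. So $\Gamma$ is exact on such modules. Now let $0\ne x\in H_c$. The map $a\otimes b\mapsto axb$ from $\Hcal_c\widehat\boxtimes\Hcal_c^{opp}$ to the diagonal bimodule $\Hcal_c$ is onto, by Theorem \ref{Thm:known}(2). Taking global sections gives $H_cxH_c=H_c$.
\end{proof}

By generic freeness, the formation of $\Ext^i(B_{c,\chi_j},H_{c+\chi_j})$ commutes with specialization on a dense open subset of $\cc$, over which these modules are free. By Lemma \ref{Lem:crit}(2) and Theorem \ref{Thm:known}(4), those with $i>0$ vanish there. So there is $0\ne f\in\C[\cc]$ such that all the families $B_{c,\chi_j}$ are projective over $\{f\neq0\}$.

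Fix $\theta\in\Lambda\cap\mathsf C$ at which the top degree part of $f$ is nonzero. The bimodule $B_{c,\theta}$ is a tensor product of bimodules $B_{c+\psi,\chi_j}$. So it is projective over $\{g\ne0\}$, where $g$ is a product of translates of $f$. The top degree part of $g$ is nonzero at $\theta$. Put $\nu=\deg g$.

\subsection{Reduction modulo $p$}\label{SS:red}
Fix a homogeneous system of parameters $z=(z_1,\dots,z_{2n})$ in $\C[V]^W$. Take a finitely generated ring $\mathsf R\subset\C$ containing $1/(2|W|)$ and the roots of unity of order $2|W|$. Enlarge it so that $V,z,X,\Pro,\Rcal,D_j$, the identification $\Lambda\otimes\C=\cc$ and the $r$ families $B_{c,\chi_j}$ have flat models over $\mathsf R$. After a further enlargement, the following hold on every geometric fiber.
\begin{itemize}
\item[(a)] $X$ is smooth in codimension $2$ and $X^{reg}$ is symplectic. The sheaf $\Rcal$ is maximal Cohen--Macaulay, and on $X^{reg}$ it is the endomorphism sheaf of a vector bundle. Each $\Str(-D_j)$ is globally generated, and each component of $D_j$ maps onto the image of some $V^\sigma$.
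\item[(b)] $\Gamma(\Rcal)=R$, and $\Rcal(\chi)$ has no higher cohomology for $\chi\in\Lambda^+$. Formulas (\ref{eq:I}) hold. The twists are autoequivalences and act on $K_0(W)$ as they do over $\C$.
\item[(c)] Define $B_{c,\chi}$, for $\chi\in\Lambda^+$, as a derived tensor product of bimodules $B_{c+\psi,\chi_j}$. By (b), it is a filtered bimodule with associated graded $I_\chi$. Every line in direction $\theta$ contains at most $\nu$ parameters $c$ for which $B_{c,\theta}$ is not projective.
\end{itemize}
Only (b) involves infinitely many conditions. For $i>0$, the module $\bigoplus_{\chi\in\Lambda^+}H^i(X_{\mathsf R},\Rcal(\chi))$ is finite over a finitely generated $\mathsf R$-algebra, because the $\Str(\chi_j)$ are globally generated. So it vanishes after one localization of $\mathsf R$. The rest of (b) follows from the cases $\chi=\chi_j$.

Until the end of \ref{SS:cellsH}, fix a homomorphism $\mathsf R\to\F_p$. Note that $p\equiv1$ modulo $2|W|$. We work over an algebraically closed field $k\supset\F_p$ of cardinality continuum. Put
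$$O=k[[V]],\qquad A=O\#W.$$
The twists $M\mapsto M(\chi)$ make sense for $A$, and $K_0(A)=K_0(W)$.

Let $\mathcal Q$ be the set of prime ideals of $O$ defining the subspaces $V^\sigma$, where $\sigma$ is a symplectic reflection. For $\q\in\mathcal Q$, let $G_\q$ be the pointwise stabilizer of the subspace. Its nontrivial elements are symplectic reflections. The completion of $A$ at the prime $\q\cap O^W$ is Morita equivalent to $\widehat O_\q\#G_\q$, and this algebra has global dimension $2$. On $K_0$, completion is restriction from $W$ to $G_\q$. We write $\len_\q$ for the length of the localization at $\q$.

\begin{Lem}\label{Lem:codim2}
Fix $j$, and let $J_m\subset A$ be the completion of $I_{m\chi_j}$. Let $\q\in\mathcal Q$.
\begin{enumerate}
\item All associated primes of the $O$-module $A/J_m$ lie in $\mathcal Q$.
\item $\len_\q(A/J_m)=m^2\len_\q(A/J_1)$.
\item $[A/J_m]=m[A/J_1]$ after restriction to $G_\q$.
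\end{enumerate}
\end{Lem}
\begin{proof}
We may argue before completing. With $D=D_j$, we have $R/I_{m\chi_j}=R\Gamma(\Rcal|_{mD})$. The sheaf $\Rcal|_{mD}$ is Cohen--Macaulay, so the support of a nonzero section is a union of components of $D$. This gives (1).

Localize $Y$ at the image of $\q$. Then $X$ becomes a regular surface $X'$ with trivial canonical bundle, $D$ becomes a proper curve, and $\Rcal$ becomes a vector bundle of rank $|W|^2$ with trivial determinant. By Riemann--Roch and adjunction, $\Rcal|_{mD}$ has Euler characteristic $-\frac12|W|^2m^2(D\cdot D)$. This gives (2).

The closed fiber of $X'$ has dimension at most $1$, so two general sections of $\Str(-D)$ have no common zero on $X'$. Their Koszul complex gives, after our localization, exact sequences
$$0\to I_{m\chi_j}\to I_{(m+1)\chi_j}^{\oplus2}\to I_{(m+2)\chi_j}\to0\qquad(m\geqslant0).$$
This gives (3).
\end{proof}

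\subsection{The operation $\Phi$}
Let $\Weyl_\hbar$ be the Weyl algebra with relations $[u,v]=\hbar^2\omega(u,v)$, completed at $(V,\hbar)$. Put $A_\hbar=\Weyl_\hbar\#W$, so that $A_\hbar/\hbar A_\hbar=A$. The $p$th powers of vectors form a space $V^{(1)}$, and $\Weyl_\hbar$ is free of rank $p^{2n}$ over its central subalgebra $Z=k[[V^{(1)},\hbar]]$. Let $z_i^{(1)}\in Z^W$ be the element obtained from $z_i$ by replacing each $v\in V_{\F_p}$ with $v^p$. It reduces to $z_i^p$ modulo $\hbar$. The algebra $A_\hbar$ is finite and free over $k[[z^{(1)},\hbar]]$, so Lemma \ref{Lem:lift} applies to it.

The algebraic closure of $k((\hbar))$ has the same cardinality as $k$, so it is isomorphic to $k$. Fix an isomorphism. Together with $v^p\mapsto v$ for $v\in V_{\F_p}$, it defines a $W$-equivariant homomorphism
$$\phi:Z\to O,\qquad \phi(z_i^{(1)})=z_i.$$
It is flat, being a localization followed by a completion and an extension of the coefficient field. We write $\phi^*$ for base change along $\phi$. On $A_\hbar$-modules this agrees with the flat central base change along $Z^W\to O^W$.

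The closed fiber of $\phi^*\Weyl_\hbar$ is a matrix algebra $\End(S)$ with $\dim S=p^n$. Since $p^n$th roots in $k$ are unique, the action of $W$ on $\End(S)$ lifts uniquely to a homomorphism $W\to\operatorname{SL}(S)$. Lift $S$ to a projective $\phi^*A_\hbar$-module. As an $O\#W$-module the lift is $S\otimes O$. So $\phi^*\Weyl_\hbar=\End(S)\otimes O$ equivariantly, and
$$\phi^*A_\hbar\cong\End(S)\otimes A.$$

The Brauer character of $S$ is
\begin{equation}\label{eq:Weil}
w\mapsto p^{\frac12\dim V^w}.
\end{equation}
Indeed, choose complementary $w$-stable Lagrangian subspaces, and let $\zeta_1,\dots,\zeta_n$ be the eigenvalues of $w$ on one of them. Then $S=k[x_1,\dots,x_n]/(x_i^p)$, and the operator $x_i\mapsto\zeta_ix_i$ implements $w$. It has determinant $1$, as $2|W|$ divides $p-1$. Finally, $1+\zeta_i+\dots+\zeta_i^{p-1}=1$ whenever $\zeta_i\ne1$.

For a rigid complex $M$ over $A$, let $M_\hbar$ be its lift to $A_\hbar$. Define a complex $\Phi M$ over $A$ by
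$$\phi^*M_\hbar=S\otimes\Phi M.$$

\begin{Lem}\label{Lem:Phi}
The operation $\Phi$ preserves direct sums, the relation $\geqslant$, and the property of being silting. It sends rigid torsion free modules to torsion free modules. We have $[\Phi M]=[S][M]$ and $\Phi A\cong A^{\oplus p^n}$.
\end{Lem}
\begin{proof}
The first sentence follows from Lemma \ref{Lem:lift} and flatness. If $M$ is a module, then $M_\hbar$ is a module without $\hbar$-torsion. Its $Z$-torsion submodule $t$ is killed by an element not divisible by $\hbar$, and $t/\hbar t$ embeds into $M$. So $t=0$ if $M$ is torsion free, and then $\phi^*M_\hbar$ is torsion free. Finally, $\Phi(O\otimes U)=O\otimes S^*\otimes U$ for a representation $U$ of $W$, and $S^*\cong S$ by (\ref{eq:Weil}).
\end{proof}

\begin{Prop}\label{Prop:scale}
For every rigid $M$ and every $\chi\in\Lambda$, we have $\Phi(M(p\chi))\cong(\Phi M)(\chi)$.
\end{Prop}
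\begin{proof}
The $\chi$ for which this holds for all $M$ form a subgroup, so we take $\chi=\chi_j$. Use the notation of Lemma \ref{Lem:codim2}, and let $J_\hbar$ be the lift of the rigid left module $J_p$. We will realize $J_\hbar$ as a two-sided ideal of $A_\hbar$ that reduces to $J_p$ and satisfies $\phi^*J_\hbar=\End(S)\otimes J_1$. This suffices, since the lift of $M(p\chi)$ is then $J_\hbar\otimes^L_{A_\hbar}M_\hbar$.

{\it Step 1: comparison in codimension two}. Let $\q\in\mathcal Q$. The modules $\Phi J_p$ and $J_1^{\oplus p^n}$ have the same rank. At $w\in G_\q\setminus\{1\}$ the character of $[A]$ vanishes. So by Lemma \ref{Lem:codim2}(3) the character of $[J_p]$ at $w$ is $p$ times that of $[J_1]$, while that of $S$ is $p^{n-1}$. Hence the two modules have the same class in $K_0(G_\q)$. Both are rigid and torsion free, so their completions at $\q$ are rigid of projective dimension at most $1$. By Lemma \ref{Lem:lift}(3), these completions are isomorphic.

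{\it Step 2: a flatness criterion}. Put $\tilde\q=\phi^{-1}(\q)$ and $\q_0=(\tilde\q,\hbar)$. These are primes of $Z$, and $\phi(\tilde\q)$ generates $\q$. So $\len_{\tilde\q}E=\len_\q\phi^*E$ for a finite $Z$-module $E$. On the other hand, an $O$-module $N$ is a $Z$-module via reduction modulo $\hbar$, and then $\len_{\q_0}N=p^{2n-2}\len_\q N$.

Suppose that all associated primes of $E/\hbar E$ have the form $\q_0$, and that
$$\len_{\q_0}(E/\hbar E)\leqslant\len_{\tilde\q}E\qquad\text{for all }\q\in\mathcal Q.$$
We claim that $E$ has no $\hbar$-torsion, and that all associated primes of $\phi^*E$ lie in $\mathcal Q$.

Let $E'$ and $E''$ be the kernel and the image of $E\to\prod_\q E_{\tilde\q}$. Since $E''$ has no $\hbar$-torsion, the sequence $0\to E'/\hbar E'\to E/\hbar E\to E''/\hbar E''\to0$ is exact. The associativity formula for multiplicities gives $\len_{\q_0}(E''/\hbar E'')\geqslant\len_{\tilde\q}E$. So $E'/\hbar E'$ vanishes at every $\q_0$. It is therefore zero, and $E'=0$. Each $E_{\tilde\q}$ has finite length, so all associated primes of $E$ have the form $\tilde\q$. The claim follows by flatness of $\phi$.

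{\it Step 3: $J_\hbar$ is an ideal}. Put $l_\q=\len_\q(A/J_1)$ and $E=\Ext^1_{A_\hbar}(J_\hbar,A_\hbar)$. The module $E/\hbar E$ embeds into
$$\Ext^1_A(J_p,A)=\Ext^2_O(A/J_p,O).$$
The right side equals $\Hom_O(A/J_p,O/(x,y))$ for a regular sequence $x,y$ annihilating $A/J_p$, so its associated primes lie in $\mathcal Q$. By local duality and Lemma \ref{Lem:codim2}(2), its length at $\q$ is $p^2l_\q$. Thus $\len_{\q_0}(E/\hbar E)\leqslant p^{2n}l_\q$. On the other hand, $\phi^*E=S^*\otimes\Ext^1_A(\Phi J_p,A)$ has length $p^{2n}l_\q$ at $\q$, by Step 1. By Step 2, $E$ has no $\hbar$-torsion.

It follows that the inclusion $J_p\subset A$ lifts to a map $J_\hbar\to A_\hbar$. The lift is injective, and its cokernel has no $\hbar$-torsion. Since $A/J_p$ is supported in codimension $2$, we have $\Hom(J_p,A)=A=\End(J_p)$. All endomorphisms of $J_p$ lift to $J_\hbar$. So $\End(J_\hbar)\to\Hom(J_\hbar,A_\hbar)$ is onto, by Nakayama's lemma. In particular, right multiplications preserve $J_\hbar$, and it is a two-sided ideal.

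{\it Step 4: identification of the ideal}. Write $\phi^*J_\hbar=\End(S)\otimes J'$ for an ideal $J'\subset A$. Then $\Phi J_p=(J')^{\oplus p^n}$, and $A/J'$ is supported in codimension at least $2$. So $J'$ is the annihilator of $(\Phi J_p)^{**}/\Phi J_p$, and $J_1$ is recovered from $J_1^{\oplus p^n}$ in the same way. By Step 1, the ideals $J'$ and $J_1$ agree at every $\q\in\mathcal Q$.

Now Step 2 applies to $A_\hbar/J_\hbar$, since both lengths equal $p^{2n}l_\q$. So all associated primes of $A/J'$ lie in $\mathcal Q$. The same holds for $A/J_1$, and therefore $J'=J_1$.
\end{proof}

\subsection{Fractional twists}
For $\chi\in\Lambda$ and $m\geqslant0$, consider the silting complex $T_{\chi,m}=\Phi^m(A(\chi))$. Proposition \ref{Prop:scale} gives
$$T_{p\chi,m+1}\cong T_{\chi,m}^{\oplus p^n},\qquad T_{\chi+p^m\psi,m}\cong T_{\chi,m}(\psi).$$
Hence $\tau(s):=\add T_{\chi,m}$ depends only on $s=\chi/p^m\in\Lambda[1/p]$. Since $A\geqslant A(\psi)$ for $\psi\in\Lambda^+$, we have
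\begin{equation}\label{eq:mono}
\tau(s)\geqslant\tau(s')\qquad\text{if }s'-s\in\overline{\mathsf C}.
\end{equation}
The proposition also gives the polynomial identity $[S]\beta(px)=p^n\beta(x)$. Therefore
\begin{equation}\label{eq:class}
[T_{\chi,m}]=[S]^m\beta(\chi)=p^{nm}\beta(\chi/p^m).
\end{equation}

\begin{Lem}\label{Lem:step}
There is a constant $\gamma$, independent of $\chi$ and $m$, with the following property. Let $q=p^m$, $T=T_{\chi,m}$ and $T'=T_{\chi\pm\chi_j,m}$. If the multiplicity $\mu$ of each indecomposable summand of $T$ satisfies $\mu^2>\gamma q^{2n-1}$, then $\add T=\add T'$.
\end{Lem}
\begin{proof}
For bounded complexes $M,N$ of projective $A$-modules, put
$$h_q(M,N)=\sum_i\dim H^i\big(\Hom^\bullet_A(M,N)/(z_1^q,\dots,z_{2n}^q)\big).$$
This number has three properties.

First, it does not change when $M$ and $N$ are twisted by the same $\chi$, since twists are linear over $O^W$.

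Second, let $M_\hbar,N_\hbar$ be any lifts, and write $\phi^*M_\hbar=S\otimes M'$ and $\phi^*N_\hbar=S\otimes N'$. Then $h_q(M',N')\leqslant h_{pq}(M,N)$. Indeed, $\Hom^\bullet(M_\hbar,N_\hbar)$ modulo the elements $(z^{(1)}_i)^q$ is a complex of finite free $k[[\hbar]]$-modules. Its generic fiber computes the left side and its closed fiber computes the right side.

Third, $h_q(M,N)$ is bounded by a constant times $q^{2n-1}$ if $M$ or $N$ has torsion cohomology. In that case $\Hom^\bullet(M,N)$ is a generically exact complex of free $k[[z]]$-modules, so some nonzero $a\in k[[z]]$ acts on it null-homotopically. Let $(F,\partial)$ be its reduction modulo the $z_i^q$. Then
$$\dim H^*(F)\leqslant\dim(\ker\partial/a\ker\partial)\leqslant\dim\ker(a|_F)=\dim F/aF.$$
The ideal generated by the $z_i^q$ contains $(z)^{2nq}$. So the bound follows from the Hilbert--Samuel function of $k[[z]]/(a)$.

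A nonzero section of $\Str(\chi_j)$ gives a triangle $L_j\to A\to A(\chi_j)$ in which $L_j$ has torsion cohomology. Choose $\gamma$ such that $h_q(L_j,A)$ and $h_q(A(\chi_j),L_j)$ are at most $\gamma q^{2n-1}$ for all $q$ and $j$.

Consider the plus sign. Twist the triangle by $\chi$, and then lift and apply $\phi^*$, $m$ times. The second arrow lifts each time, by (\ref{eq:mono}) and Lemma \ref{Lem:lift}(1). We obtain a triangle $L\to T\to T'$ with $h_1(L,T)\leqslant\gamma q^{2n-1}$. Let a bar denote reduction modulo $(z)$. If $P$ is an indecomposable summand of $T$ of multiplicity $\mu$, then
$$\dim\Hom(\bar L,\bar P)\leqslant\gamma q^{2n-1}/\mu<\mu.$$
So a nontrivial linear combination of the $\mu$ projections $\bar T\to\bar P$ vanishes on $\bar L$. It is a split epimorphism and factors through $\bar T'$. Hence $\bar T\in\add\bar T'$. As $\bar T'$ is rigid, Lemma \ref{Lem:lift}(1) gives $T\geqslant T'\geqslant T$. Thus $\add T=\add T'$.

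For the minus sign we get a triangle $T'\to T\to L[1]$ with $h_1(T,L)\leqslant\gamma q^{2n-1}$. The same argument applies to the $\mu$ inclusions $\bar P\to\bar T$.
\end{proof}

Let $\tau$ be one of the categories $\tau(s)$, and let $P_i$ be its indecomposable objects. Their classes form a basis of $K_0(W)$. Define polynomials $d_i$ and an open set $U_\tau$ by
$$\beta(x)=\sum_id_i(x)[P_i],\qquad U_\tau=\{x\in\cc_\R\mid d_i(x)>0\text{ for all }i\}.$$

\begin{Prop}\label{Prop:const}
There is a union $U'_\tau$ of connected components of $U_\tau$ such that, for $s\in\Lambda[1/p]$, we have $\tau(s)=\tau$ if and only if $s\in U'_\tau$.
\end{Prop}
\begin{proof}
Suppose $\tau(s)=\tau$ and $s=\chi/p^m$. By (\ref{eq:class}), the multiplicity of $P_i$ in $T_{\chi,m}$ is $p^{nm}d_i(s)$. So $s\in U_\tau$.

Let $s'\in\Lambda[1/p]$ lie in the same component. Join $s$ to $s'$ by a path, and choose $\epsilon>0$ such that all $d_i\geqslant\epsilon$ in a neighborhood of the path. For large $q=p^m$, we can go from $s$ to $s'$ inside this neighborhood by steps $\pm\chi_j/q$, and also $\epsilon^2q^{2n}>\gamma q^{2n-1}$. By Lemma \ref{Lem:step} and induction, no step changes the category. So $\tau(s')=\tau$.
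\end{proof}

\subsection{Cells and the algebras $H_c$}\label{SS:cellsH}
The interior of the closure of $U'_\tau$ will be called the {\it cell} of $\tau$. Cells are pairwise disjoint open semialgebraic sets, and $s\in\Lambda[1/p]$ lies in the cell of $\tau(s)$. Let $\Sigma_p\subset\cc_\R$ be the complement of the union of the cells.

\begin{Lem}\label{Lem:compare}
Let $\chi\in\Lambda$, and let $c\in\cc(\F_p)$ be the reduction of $-\chi-\theta$. Then $B_{c,\theta}$ is projective if and only if $\chi/p$ and $(\chi+\theta)/p$ lie in the same cell.
\end{Lem}
\begin{proof}
Both conditions depend only on $\chi$ modulo $p\Lambda$, so assume $\chi\in\Lambda^+$. Put $N_0=B_{c+\theta,\chi}$ and $N_1=N_0\otimes^L_{H_{c+\theta}}B_{c,\theta}$. These are filtered modules over $H_0=\Weyl\#W$, with associated graded modules $I_\chi$ and $I_{\chi+\theta}$. Passing to associated graded modules shows that both are rigid, and that $N_0\otimes^L\bullet$ is fully faithful on perfect complexes. Hence $B_{c,\theta}$ is projective if and only if
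$$E^i:=\Ext^i_{H_0}(N_1,N_0)=\Ext^i_{H_{c+\theta}}(B_{c,\theta},H_{c+\theta})$$
vanishes for all $i>0$.

Each $E^i$ is a finite module over the central subalgebra $k[V^{(1)}]^W$. The completed Rees modules of $N_0$ and $N_1$ are the lifts of $A(\chi)$ and $A(\chi+\theta)$. So, up to an extension of scalars, the completion of $E^i$ at $0$ is $\Hom(T_{\chi+\theta,1},T_{\chi,1}[i])$. By (\ref{eq:mono}), these groups vanish for all $i>0$ exactly when $\tau(\chi/p)=\tau((\chi+\theta)/p)$.

It remains to show that the support of a nonzero $E^i$ contains $0$. Suppose it contains the image of $v\in V^{(1)}$. Let $G$ be the stabilizer of $v$, and let $V'$ be the orthogonal complement of $V^G$. The completion of $\Weyl(V^G)$ at $v$ is a matrix algebra over $k[[y]]$, where $y$ denotes coordinates on $(V^G)^{(1)}$ centered at $v$. So the completion of $H_0$ at the image of $v$ is Morita equivalent to $\Pi'[[y]]$, where $\Pi'$ is the completion of $\Weyl(V')\#G$ at $0$. By the uniqueness in Lemma \ref{Lem:lift}(2), the completions of $N_0$ and $N_1$ are induced from complexes over $\Pi'$. So the completion of $E^i$ has the form $E'[[y]]$ with $E'\neq0$. The support of $E^i$ is closed, so it contains the image of all of $(V^G)^{(1)}$, and in particular $0$.
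\end{proof}

\begin{Lem}\label{Lem:cells}
\begin{enumerate}
\item The lattice $\Lambda$ permutes the cells, and $p\Sigma_p\subset\Sigma_p$.
\item A cell containing $x$ and $y$ contains $(x+\mathsf C)\cap(y-\mathsf C)$.
\item For each open ball in $\cc_\R$ there is a finite collection of subsets of $\cc_\R$, independent of $\mathsf R\to\F_p$, that includes any cell containing the ball.
\item For $s\in p^{-1}\Lambda$, the cell containing $s+i\theta/p$ changes at most $\nu$ times as $i$ runs from $0$ to $p$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) holds because $\tau(s+\psi)$, for $\psi\in\Lambda$, and $\tau(s/p)$ are obtained from $\tau(s)$ by twisting and by applying $\Phi$. For (2), move $x$ and $y$ slightly into $\Lambda[1/p]$, and use (\ref{eq:mono}) and the antisymmetry of $\geqslant$. Part (4) follows from Lemma \ref{Lem:compare} and \ref{SS:red}(c).

For (3), translate the ball into $\mathsf C$ by an element of $\Lambda$. If the cell of $\tau$ contains it, then the $P_i$ are torsion free modules, by Lemma \ref{Lem:Phi}. On the ball we have $d_i\geqslant0$ and $\sum_id_i\operatorname{rk}_OP_i=|W|$, so $0\leqslant d_i\leqslant|W|$ there. Each $d_i$ has the form $\xi\circ\beta$ with $\xi\in\Hom(K_0(W),\Z)$. Such polynomials form a discrete subgroup, independent of $p$, of a finite dimensional space. So there are finitely many possibilities for $U_\tau$, and each has finitely many components.
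\end{proof}

\subsection{The hyperplane arrangement}\label{SS:arr}
Now we let $p$ vary. Let $K\subset\C$ be a finitely generated field containing $\mathsf R$. Write $K$ as an increasing union of finitely generated rings $\mathsf R_i\supset\mathsf R$. Each $\mathsf R_i$ maps to a number field, and hence to $\F_p$ for infinitely many $p$. Choose homomorphisms $\mathsf R_i\to\F_{p_i}$ with $p_1<p_2<\cdots$. Every element of $K$ can be reduced modulo $p_i$ for large $i$, and the reduction of a nonzero element is eventually nonzero.

Fix a nonprincipal ultrafilter on the set of the $p_i$. The phrase {\it for almost all $p$} means for all $p$ in some member of the ultrafilter.

\begin{Prop}\label{Prop:arr}
There are finitely many primitive elements $\alpha\in\Hom(\Lambda,\Z)$ with $\alpha(\theta)>0$, and for each of them a finite union $E_\alpha\subset\Q\setminus\Z$ of cosets of $\Z$, such that for almost all $p$
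$$\Sigma_p=\bigcup_\alpha\{x\in\cc_\R\mid\alpha(x)\in E_\alpha\}.$$
\end{Prop}
\begin{proof}
Call a subset of $\cc_\R$ a {\it stable cell} if it is a cell for almost all $p$. Stable cells are pairwise disjoint and are permuted by $\Lambda$. Let $\Sigma$ be the complement of their union.

{\it Step 1: each line $u+\R\theta$ meets $\Sigma$ in at most $\nu+1$ points modulo $\Z\theta$}. Choose points $s_p\in p^{-1}\Lambda$ converging to $u$. By Lemma \ref{Lem:cells}(4), the cell of $s_p+i\theta/p$ changes for at most $\nu$ values $i/p\in[0,1]$. Along the ultrafilter these values have at most $\nu$ limits. Let $t\in(0,1)$ be different from the limits. There is $\epsilon>0$ such that, for almost all $p$, the points $s_p+i\theta/p$ with $|i/p-t|<\epsilon$ lie in a single cell. By Lemma \ref{Lem:cells}(2), this cell contains a fixed ball around $u+t\theta$. By Lemma \ref{Lem:cells}(3), it is the same set for almost all $p$. So $u+t\theta\notin\Sigma$.

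In particular, $\Sigma$ is nowhere dense. Also $\R\theta\setminus\Sigma$ is covered by finitely many $\Lambda$-orbits of stable cells. So $\Sigma_p\cap\R\theta$ is finite modulo $\Z\theta$ for almost all $p$.

{\it Step 2: walls are flat}. Let $F$ be a connected smooth hypersurface contained in the boundary of a stable cell. Then $F\subset\Sigma$, and $F\subset\Sigma_p$ for almost all $p$. For such $p$, Lemma \ref{Lem:cells}(1) gives $p^mF+\Lambda\subset\Sigma_p$ for all $m$.

Take $x\in F$, and let $y$ be a limit point of the sequence $p^mx$ modulo $\Lambda$. Every tangent vector to $F$ at $x$ is a limit of vectors $p^m(x_m-x)$ with $x_m\in F$. Hence the closed set $\Sigma_p$ contains $y+T_xF+\Lambda$. Since $0\notin\Sigma_p$, the subgroup $T_xF+\Lambda$ is not dense, so the hyperplane $T_xF$ is rational. By continuity it does not depend on $x$. Thus $F$ is open in a hyperplane $\{\alpha=a\}$, with $\alpha\in\Hom(\Lambda,\Z)$ primitive and $a\in\R$. By Step 1, $\alpha(\theta)\ne0$. We choose the sign so that $\alpha(\theta)>0$.

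{\it Step 3: walls extend to rational hyperplanes}. For large $m$, the set $p^mF+\Lambda$ contains the whole hyperplane $\{\alpha=p^ma\}$. So, for almost all $p$ and large $m$, the points $p^ma\theta/\alpha(\theta)$ lie in $\Sigma_p\cap\R\theta$. This set is finite modulo $\Z\theta$, which forces $a\in\Q$. If $p$ does not divide the denominator of $a$, then $p^ma\equiv a$ modulo $\Z$ for arbitrarily large $m$. Thus the family of hyperplanes $\{\alpha\in a+\Z\}$ lies in $\Sigma_p$ for almost all $p$. It therefore lies in $\Sigma$, and $a\notin\Z$.

{\it Step 4: conclusion}. Intersect the families from Step 3 with a general line in direction $\theta$. By Step 1, there are at most $\nu+1$ of them. Let $\Sigma'\subset\Sigma$ be their union.

A stable cell is semialgebraic and is the interior of its closure. So smooth hypersurfaces are dense in its boundary, and the boundary lies in $\Sigma'$. Each component of $\cc_\R\setminus\Sigma'$ meets a stable cell, because $\Sigma$ is nowhere dense, and hence lies in that cell. There are finitely many components modulo $\Lambda$. So $\Sigma_p=\Sigma'$ for almost all $p$.
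\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
Let $c\in\cc(K)$. We claim that, over $\C$,
\begin{equation}\label{eq:final}
B_{c,\theta}\text{ is not projective}\iff\alpha(c)\in E_\alpha\cap(-\alpha(\theta),0)\text{ for some }\alpha.
\end{equation}

By generic freeness, the modules $\Ext^j(B_{c,\theta},H_{c+\theta})$ computed over $\mathsf R_i$ are free for large $i$. So $B_{c,\theta}$ is projective if and only if its reduction is projective for almost all $p$. Given $p$, choose $\chi\in\Lambda$ congruent to $-c-\theta$. By Lemmas \ref{Lem:compare} and \ref{Lem:cells}(2), the reduction fails to be projective exactly when the open segment from $\chi/p$ to $(\chi+\theta)/p$ meets $\Sigma_p$. For almost all $p$, this means that there are $\alpha$ and $a\in E_\alpha$ such that
$$a':=pa-\alpha(\chi+\theta)\in(-\alpha(\theta),0).$$

Let $N$ be a common denominator for the sets $E_\alpha$. For almost all $p$, multiplication by $p$ is a bijection of $\frac1N\Z/\Z$. It preserves $E_\alpha/\Z$, since $p\Sigma_p\subset\Sigma_p$. Consequently $a\mapsto a'$ is a bijection from $E_\alpha$ to the set of elements of $E_\alpha$ congruent to $\alpha(c)$ modulo $p$. So the reduction fails to be projective exactly when, for some $\alpha$, the number $\alpha(c)$ is congruent modulo $p$ to an element of the finite set $E_\alpha\cap(-\alpha(\theta),0)$. This happens for almost all $p$ if and only if some $\alpha(c)$ belongs to the corresponding set. We have proved (\ref{eq:final}).

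Let $\Xi$ be the set of functions $\alpha/a$ with $a\in E_\alpha$. Recall that $\alpha(\theta)$ is a positive integer, and that $E_\alpha$ is stable under $\Z$ and contains no integers. So (\ref{eq:final}) and Lemma \ref{Lem:crit} give, for $c\in\cc(K)$:
\begin{itemize}
\item $H_c$ is not simple if and only if $\alpha(c)\in E_\alpha$ for some $\alpha$;
\item abelian localization fails if and only if $\alpha(c)$ is a negative element of $E_\alpha$ for some $\alpha$.
\end{itemize}
The hyperplanes are rational and form a locally finite family, so they are determined by the rational points of their union. By the first statement, $\Xi$ is therefore independent of $K$, of the primes and the ultrafilter, and of the $\chi_j$ and $\theta$. Every $c\in\cc$ lies in some $\cc(K)$, so both statements hold for all $c$. The second says that abelian localization holds if and only if $\eta(\theta)>0$ for all $\eta\in\Xi$ with $\eta(c)=1$.

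It remains to replace $\theta$ with the whole ample cone. Given $\eta\in\Xi$, take $c$ on the hyperplane $\{\eta=1\}$ and on no other hyperplane of the arrangement. Then $\eta(\theta)>0$ if and only if abelian localization holds at $c$. So the sign of $\eta(\theta)$ does not depend on the choices in \ref{SS:transl}. The rays of the $\chi_j$, and hence that of $\theta$, can be taken arbitrarily close to any given ample ray. Thus $\eta$ has constant sign on a dense subset of the ample cone. As the cone is open, $\eta$ has that sign on all of it. This completes the proof.

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{Cor:gen}]
(1) If $\alpha\in\Xi$ and $\alpha(c)=1$, then $\alpha(\operatorname{Re}c)=1$. So $\alpha$ is not negative on the ample cone, and hence is positive on it.

(2) Combine Theorem \ref{Thm:main} with parts (2) and (3) of Theorem \ref{Thm:known}.

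(3) Under the Morita equivalence, the functor becomes $\M\mapsto e\Gamma(\M)$ on $\Coh\Hcal_c$. This proves the first claim and the ``if'' part of the second. Conversely, suppose the functor is an equivalence. As in Lemma \ref{Lem:crit}(1), coherent $\Dcal_c$-modules have no higher cohomology. So $eR\Gamma$ kills no nonzero object of $D^b(\Coh\Hcal_c)$. By Theorem \ref{Thm:known}(1), $e$ kills no nonzero $H_c$-module, so $c$ is spherical. Then abelian localization holds for $\Hcal_c$, and $c$ is dominant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:cyc}]
The algebra $H_c$ is simple if and only if its category $\Str$ is semisimple, \cite[Section 6]{BC}. By \cite[Section 5]{GGOR}, this holds if and only if the Hecke algebra is semisimple. By Ariki's criterion \cite{Ar}, semisimplicity fails exactly when $q$ is a root of unity of order between $2$ and $n$, or when $q^mQ_i=Q_j$ for some $i\ne j$ and $|m|<n$. This determines $\Xi$, and Theorem \ref{Thm:main}(2) gives the stated inequalities.
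\end{proof}

\section{Conjectural generalization}\label{S:open}
Let $Y$ now be any conical symplectic singularity and $X$ a $\Q$-factorial terminalization. Proposition \ref{Prop:arr} uses only formal properties of the cells. What is special to $V/W$ is the parameter $c=0$: its quantization splits in characteristic $p$ and returns the algebra we started from. This is why $\Phi$ can be iterated, and why the inequalities in Theorem \ref{Thm:main} are homogeneous. We expect some base point to play the same role in general, but we have no proof.

\begin{Conj}
There is a maximal Cohen--Macaulay sheaf of algebras on $X$, Azumaya over $X^{reg}$ and without higher cohomology, whose quantizations $\Hcal_\lambda$, $\lambda\in H^2(X^{reg},\C)$, have the following property. For some rational point $\lambda_0$ and some periodic, locally finite arrangement of rational hyperplanes $\{\alpha(\lambda-\lambda_0)=1\}$, the functor $\Gamma$ on $\Coh\Hcal_\lambda$ is an equivalence if and only if each $\alpha$ whose hyperplane contains $\lambda$ is positive on the ample cone.
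\end{Conj}

\end{document}
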